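\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\numberwithin{equation}{subsection}

\begin{document}

\title{Small Euclidean cubes with large cross sections}
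\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smoothly embedded cubes in $\R^n$, $n\geq 4$, of arbitrarily small volume, in which every cross section, in every direction and of every dimension from $2$ to $n-1$, has area at least one. Cross sections may be cycles with coefficients in any abelian group, in particular in $\Z_2$. So neither Besicovitch's inequality nor the duality of moduli extends to a pair of dimensions both greater than one, even in flat space, even up to a constant, and whatever coefficients are used.

The cubes are made from quantum codes over $\Z$. The codes need not be sparse, and a random matrix of zeros and ones is good enough.
\end{abstract}

\maketitle

\section{Small Euclidean cubes with large cross sections}

\subsection{Introduction}
However a square is deformed, its area is at least the product of the two distances between opposite sides. This is Besicovitch's answer \cite{Bes} to a question of Loewner. Together with its conformally invariant relative, the duality of extremal lengths, it is among the oldest tools for comparing the size of a space with the sizes of things inside it. Both facts persist in higher dimensions as long as one of the two things being compared is a curve, because a distance function is then available. The subject of this paper is what happens when there are no curves, the first case being two families of surfaces in a domain of $\R^4$. We begin by saying what is to be measured.

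Write $[n]=\{1,\dots,n\}$ and $I=[-1,1]$. For $J\subset[n]$, let $J^c$ be its complement, let $y_J=\pi_J(y)\in\R^J$ be the corresponding coordinates of $y\in\R^n$, and put
\[
 \de_JI^n=\{y\in I^n: |y_i|=1\text{ for some }i\in J\}.
\]
A \emph{cube} is a domain $Q=\Phi(I^n)$, where $\Phi$ is a diffeomorphism of $\R^n$, with marked faces $\de_JQ=\Phi(\de_JI^n)$. It always carries the Euclidean metric. For any abelian group $G$ we have $H_{|J|}(Q,\de_JQ;G)\cong G$. The symbol $\cH^k$ denotes Hausdorff measure, normalized to be Lebesgue measure on $\R^k$.

\begin{definition}
A \emph{$J$-section} of $Q$ with coefficients in $G\neq0$ is the support of a relative singular cycle representing a nonzero element of $H_{|J|}(Q,\de_JQ;G)$. The infimum of $\cH^{|J|}$ over these sets is $\area_J(Q;G)$.
\end{definition}

When $J$ has one element, this is the distance in $Q$ between two opposite faces. Each partition $\cP$ of $[n]$ now suggests an inequality
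\begin{equation}\label{eq:bes}
 \prod_{J\in\cP}\area_J(Q;G)\leq C\vol(Q),
\end{equation}
which for a rectangular box is an equality with $C=1$. If at most one block of $\cP$ has more than one element, then \eqref{eq:bes} holds for all cubes with $C=1$. For this circle of results see \cite{Bes,Alm,Der} and \cite[\S7]{Gro83}.

There is a weighted form of the same problem. The \emph{$p$-modulus} \cite{Fug} of a family $\Gamma$ of $k$-dimensional sets is
\[
 \Mod_p(\Gamma)=\inf\Big\{\int\rho^p\,:\ \rho\geq0\text{ Borel},\ \int_S\rho\,d\cH^k\geq1\text{ for all }S\in\Gamma\Big\}.
\]
Let $\Gamma_J$ and $\Gamma_{J^c}$ be families of cross sections in complementary directions, and let $1/p+1/q=1$. \emph{Duality of moduli} is the identity
\begin{equation}\label{eq:dual}
 \Mod_p(\Gamma_J)^{1/p}\,\Mod_q(\Gamma_{J^c})^{1/q}=1 .
\end{equation}
For curves and separating sets, it goes back to Gehring \cite{Geh} and Ziemer \cite{Zie}. Freedman and He \cite{FHe} raised the question of a duality in higher dimension and codimension. Lohvansuu \cite{Loh} took it up for integral cycles in Euclidean cubes, proved ``$\leq$'' in \eqref{eq:dual}, and asked about the lower bound. Kangasniemi and Prywes \cite{KP} obtained an exact duality for a larger modulus, defined by differential forms, and this again gives ``$\leq$'' for the classical one. Taking $\rho$ constant shows that any positive lower bound in \eqref{eq:dual} would imply \eqref{eq:bes} for $\cP=\{J,J^c\}$. Thus \eqref{eq:bes} is the weakest of these statements, and the hardest to refute.

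If curvature is permitted, inequalities of this type are known to fail. This is \emph{systolic freedom}. Over $\Z$ it was discovered by Gromov \cite{Gro96} and shown to be widespread by Babenko and Katz \cite{BK}. Those examples exploit the fact that a multiple of a class can be disproportionately cheap, and one may hope to defeat them by changing coefficients. Over $\Z_2$ the first examples were found by Freedman \cite{Fre}, and examples with a power law by Freedman and Hastings \cite{FH}, from sparse quantum codes. In all of this work the metric is the thing being designed. In our problem the metric is given and only the boundary can be moved. What we want to know is whether flatness, together with a good choice of coefficients or a generous enough notion of surface, restores the inequality.

To deal with all such choices at once we use a notion of cross section which has no coefficients.

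\begin{definition}
A compact set $S\subset Q$ is a \emph{$J$-barrier} if it meets the support of every integral chain in $Q\setminus\de_JQ$ that represents a generator of $H_{n-|J|}(Q,\de_{J^c}Q;\Z)$.
\end{definition}

Every $J$-section, for every $G$, is a $J$-barrier (Lemma \ref{lem:section}). No rectifiability is assumed. Our main result is the following.

\begin{thm}\label{thm:main}
For every $n\geq4$ and $\epsilon>0$ there is a cube $Q\subset\R^n$ with $\vol(Q)<\epsilon$ such that, for every $J\subset[n]$ with $2\leq|J|\leq n-1$, every $J$-barrier $S\subset Q$ has $\cH^{|J|}(S)\geq1$.

In particular $\area_J(Q;G)\geq1$ for all these $J$ and all abelian groups $G\neq0$.
\end{thm}

The range of $J$ cannot be enlarged, since $\area_{\{i\}}\cdot\area_{\{i\}^c}\leq\vol$. Hausdorff measure ignores multiplicity, so the lower bound holds all the more for the mass of Lipschitz cycles over $\Z$ or $\Z_\nu$.

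\begin{cor}\label{cor:bes}
Fix a partition $\cP$ of $[n]$ and an abelian group $G\neq0$. There is a constant $C$ for which \eqref{eq:bes} holds for all cubes in $\R^n$ if and only if at most one block of $\cP$ has more than one element.
\end{cor}

\begin{cor}\label{cor:mod}
In the cube of Theorem \ref{thm:main}, let $2\leq|J|\leq n-2$, and let $\Gamma_J$ and $\Gamma_{J^c}$ be any families of $J$-barriers and $J^c$-barriers, for example all sections mod $2$, or all barriers. Then for all $p,q\in(1,\infty)$ with $1/p+1/q=1$,
\[
 \Mod_p(\Gamma_J)^{1/p}\,\Mod_q(\Gamma_{J^c})^{1/q}<\epsilon .
\]
\end{cor}

The proof turns a quantum code into a cube. One of its steps, realizing a given integer matrix by gluing perforated cells along their boundary spheres so that code distance bounds area from below, is a technique of Freedman and Hastings \cite{FH}. They need the matrix to be sparse, because each nonzero entry costs volume. Here the qubits are the only part of the code that costs volume, and everything else is pushed outside the cube. Lower bounds on area come from the familiar device of averaging over translations.

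\subsection{Codes over the integers}
Let $M$ be an $m\times m$ matrix of zeros and ones, put $N=2m$, and let $\one\in\Z^m$ be the all ones vector. We associate to $M$ two kinds of vectors in $\Z^N$:
\begin{equation}\label{eq:logical}
\begin{aligned}
 x&=(u,\,Mu), && u\in\Z^m,\quad \textstyle\sum_iu_i=1,\\
 z&=(\one-M^Tb,\,b), && b\in\Z^m .
\end{aligned}
\end{equation}
Call these \emph{$X$-vectors} and \emph{$Z$-vectors}. Every $X$-vector has inner product $1$ with every $Z$-vector.

\begin{definition}
$M$ has \emph{distance at least $d$} if for every $T\subset[N]$ with $|T|<d$ there are an $X$-vector and a $Z$-vector which vanish on $T$.
\end{definition}

\begin{note}
Reduced mod $2$, the vectors \eqref{eq:logical} are the logical operators of a CSS code \cite{CS,Ste} that stores one qubit in $N$. The definition asks that logical operators can be cleaned off any small set, as in \cite{BT}. We ask for this over $\Z$, which is what lets one cube serve for all coefficient groups. Cryptographers meet the same requirement in black-box secret sharing \cite{DF,CF}.
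\end{note}

Appendix \ref{app:codes} shows that distance of order $N/\log N$ can be achieved. Let $\beta_n$ be the number of partitions of $[n]$ into two or more blocks, all of size at least two. Theorem \ref{thm:main} follows from the appendix and the following statement about an arbitrary code, since $N/d^2\to0$.

\begin{thm}\label{thm:template}
Let $n\geq4$, let $M$ have distance at least $d\geq1$, and let $\eta>0$. There is a cube $Q\subset\R^n$ such that:
\begin{itemize}
\item[(1)] $\vol(Q)\leq\beta_nN/d^2+\eta$.
\item[(2)] If $2\leq|J|\leq n-1$, then $\cH^{|J|}(S)\geq1$ for every $J$-barrier $S\subset Q$.
\end{itemize}
\end{thm}

From now on $\cJ=\{J\subset[n]:2\leq|J|\leq n-1\}$. Chains have integer coefficients unless we say otherwise. A polyhedral chain is regarded as a singular chain by triangulating its support, and a chain \emph{meets} or \emph{misses} a set if its support does.

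\subsection{Barriers and probes}
The two lemmas of this subsection are topological, so we may take $Q=I^n$. The first is the usual intersection number argument.

\begin{lemma}\label{lem:section}
Every $J$-section, with any coefficients, is a $J$-barrier.
\end{lemma}

\begin{proof}
Let $a$ represent $g\neq0$ in $H_{|J|}(I^n,\de_JI^n;G)$, let $b$ be a chain as in the definition of a barrier, and suppose their supports are disjoint. Multiply the $J^c$-coordinates of $a$ by a number slightly less than $1$. The supports remain disjoint, and now $a$ and $b$ are relative cycles of the pairs
\[
 (I^J,\de I^J)\times\inte I^{J^c}\qquad\text{and}\qquad \inte I^J\times(I^{J^c},\de I^{J^c}),
\]
representing $g$ and a generator. The map $(y,y')\mapsto y-y'$ sends the product of these pairs to $(\R^n,\R^n\setminus0)$. The image of $a\times b$ in $H_n(\R^n,\R^n\setminus0;G)=G$ depends only on the classes of $a$ and $b$. Computing with the coordinate cubes $I^J\times0$ and $0\times I^{J^c}$, it is $\pm g$. But disjointness of the supports says that the image chain misses $0$, so $g=0$, a contradiction.
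\end{proof}

It follows that a compact subset of $Q$ is a $J$-barrier as soon as each of its neighborhoods contains a $J$-section. This takes care of sets that span in the sense of \v{C}ech homology.

We will test barriers against chains which stick out of the cube. Let
\[
 \Omega_J=(-1,1)^J\times\R^{J^c}.
\]
A \emph{$J$-probe} is a singular $(n-|J|)$-chain in $\Omega_J$ whose boundary misses $I^n$ and which represents a generator of $H_{n-|J|}(\Omega_J,\Omega_J\setminus I^n)\cong\Z$. Since $\Omega_J$ is convex, any chain in $\Omega_J$ with the same boundary as a $J$-probe is a $J$-probe.

\begin{lemma}\label{lem:probe}
Every $J$-barrier in $I^n$ meets every $J$-probe.
\end{lemma}

\begin{proof}
Suppose the probe $c$ misses the barrier $S$. Subdivide $c$ into simplices of diameter less than the distance from its support to $S$, and discard those which miss $I^n$. What remains is still a probe. Apply the nearest point retraction $\R^n\to I^n$ to it. No point moves further than the diameter of a simplex, so the image misses $S$. The retraction maps $\Omega_J$ into $I^n\setminus\de_JI^n$, and it induces an isomorphism from the homology of $(\Omega_J,\Omega_J\setminus I^n)$ to that of $(I^n,\de_{J^c}I^n)$. So the image is one of the chains which $S$ is required to meet.
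\end{proof}

\subsection{A first attempt}
This subsection is only motivation. Take $n=4$, and consider just the two directions $J=\{1,2\}$ and $J^c=\{3,4\}$. Inside a very large cube, choose a bundle of parallel planar $J$-probes, indexed by a unit square, and a similar bundle of $J^c$-probes. A barrier has to meet every plane in one of the bundles, so its area is at least $1$.

Now try to get rid of volume without spoiling this argument. The $J$-probes are allowed to cross the faces $\de_{J^c}Q$, and it does not matter how many times they do so. So we can push a thin finger in from those faces, steer it around the other bundle, and inflate it. This removes from the cube almost everything outside the other bundle. Fingers from the remaining faces do the same with the roles exchanged. The only region that neither kind of finger may enter is the intersection of the two bundles, a unit $4$-cube. We arrive at volume $1$, exactly as for a box.

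The natural next move is to split each bundle into $d$ thinner ones of cross section $1/d$. A crossing of two thin bundles has volume $1/d^2$. Unfortunately there are now $d^2$ crossings, and nothing has been gained. This is forced as long as each thin bundle consists of complete probes, for any two complementary probes intersect.

So the thin pieces should be only \emph{parts} of probes, which can be assembled into probes in many ways. We want an arrangement with far fewer than $d^2$ crossings, from which a probe of either kind can still be assembled after any $d-1$ crossings have been blocked. This is what a code provides.

\subsection{Replacing a crossing by a code}
Let $k,l\geq2$. Regard the oriented planes $L=\R^k\times0$ and $L'=0\times\R^l$ as locally finite cycles in $\R^k\times\R^l$. We will alter them inside a compact set.

\begin{lemma}\label{lem:crossing}
Let $M$ have distance at least $d$. There are distinct points $p_1,\dots,p_N\in\R^k\times\R^l$, a finite set $\cX$ of compact polyhedral $k$-cycles, and a finite set $\cZ$ of compact polyhedral $l$-cycles, with the following properties.
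\begin{itemize}
\item[(1)] For $X\in\cX$ and $Z\in\cZ$, the supports of $L+X$ and $L'+Z$ intersect only at points $p_j$.
\item[(2)] Near $p_j$, the support of $L+X$ lies in $p_j+L$ and that of $L'+Z$ lies in $p_j+L'$.
\item[(3)] Any set of fewer than $d$ of the points $p_j$ is missed by some $L+X$ and by some $L'+Z$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{The $k$-dimensional sheets.} Let $P=[-2,2]^k$. Choose pairwise disjoint closed cubes $P_{m+1},\dots,P_{2m}$ in $\inte P\setminus0$, to be used as patches. For $1\leq i\leq m$ let
\[
 P_i=P\setminus\bigcup_{h:\,M_{hi}=1}\inte P_{m+h}
\]
be $P$ perforated according to the $i$th column of $M$. Because $k\geq2$, each of $P_1,\dots,P_N$ has connected interior. If $x=(u,Mu)$ is an $X$-vector then, as chains,
\begin{equation}\label{eq:patch}
 \sum_{j=1}^Nx_jP_j=\sum_iu_i\Big(P-\sum_hM_{hi}P_{m+h}\Big)+\sum_h(Mu)_hP_{m+h}=P .
\end{equation}

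We now bend these pieces apart, like pages of a book. Put $y_j=0$ for $j\leq m$, and let $y_j$ be the center of $P_j$ for $j>m$. Write $\dist_\infty$ for distance in the maximum norm. Fix $\tau\in(0,1)$ smaller than all the numbers $\dist_\infty(y_j,\de P_j)$, and define the piecewise linear function $\phi_j=\min(\tau,\dist_\infty(\cdot,\de P_j))$ on $P_j$. Because $l\geq2$, we can choose distinct unit vectors $w_1,\dots,w_N\in\R^l$. Let
\[
 \Delta_j=\{(y,\phi_j(y)w_j):y\in P_j\},\qquad p_j=(y_j,\tau w_j),
\]
and orient $\Delta_j$ by projection to $P_j$. Then $\de\Delta_j=\de P_j\times0$. The interior of $\Delta_j$ is disjoint from $L$ and from all the other sheets, and near $p_j$ the sheet coincides with $p_j+L$. By \eqref{eq:patch},
\[
 X(x)=\sum_jx_j\Delta_j-P\times0
\]
is a cycle. The chain $L+X(x)$ is supported in the closed set
\[
 Y=\big((\R^k\setminus\inte P)\times0\big)\cup\Delta_1\cup\dots\cup\Delta_N ,
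\]
and it misses $p_j$ whenever $x_j=0$.

\textbf{The $l$-dimensional sheets.} Let $E=(\inte P\times\R^l)\setminus Y$, an open set. All $l$-cubes below lie in fibers $\{y\}\times\R^l$ and take the orientation of $\R^l$. For $y\in\inte P_j$, the boundary of a sufficiently small $l$-cube centered at $(y,\phi_j(y)w_j)$ defines a class $\mu_j\in H_{l-1}(E)$. Sliding the cube along the sheet shows that $\mu_j$ does not depend on $y$, as $\inte P_j$ is connected. Similarly the class $\mu$ of $\{y\}\times\de[-2,2]^l$ does not depend on $y\in\inte P$.

The fiber over $0$ meets $Y$ in one interior point of each of $\Delta_1,\dots,\Delta_m$ and nowhere else. The fiber over $y_{m+h}$ meets $Y$ in one interior point of $\Delta_{m+h}$, one of each $\Delta_i$ with $i\le m$ and $M_{hi}=0$, and nowhere else. So these fibers give
\[
 \mu=\sum_{i=1}^m\mu_i,\qquad \mu=\mu_{m+h}+\sum_{i=1}^m(1-M_{hi})\mu_i .
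\]
Hence $\mu_{m+h}=\sum_iM_{hi}\mu_i$, and for every $Z$-vector $z=(\one-M^Tb,b)$,
\[
 \sum_{j=1}^Nz_j\mu_j=\sum_i\mu_i+\sum_hb_h\Big(\mu_{m+h}-\sum_iM_{hi}\mu_i\Big)=\mu .
\]
Fix a small $l$-cube $\delta_j$ centered at $p_j$ which meets $Y$ only at $p_j$. By the last equation there is a polyhedral $l$-chain $F(z)$ in $E$ such that
\[
 Z(z)=F(z)+\sum_jz_j\delta_j-0\times[-2,2]^l
\]
is a cycle. The chain $L'+Z(z)$ is the sum of $\sum_jz_j\delta_j$, of $F(z)$, and of the part of $L'$ outside $0\times(-2,2)^l$. The last two have closed supports disjoint from $Y$. So $L'+Z(z)$ meets $Y$ only at those $p_j$ with $z_j\neq0$, and near $p_j$ it lies in $p_j+L'$.

Finally, for each $T\subset[N]$ with $|T|<d$, choose an $X$-vector $x$ and a $Z$-vector $z$ vanishing on $T$, and put $X(x)$ in $\cX$ and $Z(z)$ in $\cZ$.
\end{proof}

We have no estimate for the size or complexity of the chains $F(z)$, and will not need one.

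\subsection{Installing the crossings}
For each $J\in\cJ$ and $i\in J$ choose a number $a_{J,i}\in(-1,1)$, all of these numbers being distinct. Let
\[
 \Pi_J=\{y\in\R^n:y_i=a_{J,i}\text{ for all }i\in J\},\qquad D_J=\Pi_J\cap[-2,2]^n .
\]
With either orientation, $D_J$ is a $J$-probe. Two different planes $\Pi_J$ and $\Pi_{J'}$ meet only if $J\cap J'=\emptyset$. Until the end of Section \ref{sec:narrow}, ``partition'' means a partition of $[n]$ into members of $\cJ$. There are $\beta_n$ of them. For each partition $\cP$, the planes $\Pi_J$, $J\in\cP$, meet in a single point $q_\cP$, and no other plane passes through it. Choose pairwise disjoint open balls $B_\cP\subset\inte I^n$ centered at these points, such that $B_\cP$ misses $\Pi_J$ for all $J\notin\cP$.

In each partition $\cP$ select two blocks $J_1$ and $J_2$, and let $J_0$ be the union of the others, which may be empty. For $J\in\cP$ put
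\[
 d(J,\cP)=\begin{cases}d&\text{if }J=J_1\text{ or }J=J_2,\\ 1&\text{otherwise.}\end{cases}
\]
Take $q_\cP$ as origin, write $\R^n=\R^{J_1}\times\R^{J_2}\times\R^{J_0}$, and apply Lemma \ref{lem:crossing} in $\R^{J_1}\times\R^{J_2}$. Thus $\Pi_{J_2}=L\times\R^{J_0}$ and $\Pi_{J_1}=L'\times\R^{J_0}$. For $X\in\cX$ let $\hat X$ be the cone over $X$ from the origin, so that $\de\hat X=X$. The compact cycle
\[
 \de\big(\hat X\times I^{J_0}\big)
\]
agrees with $X\times\R^{J_0}$ near $\{y_{J_0}=0\}$. If it is added to $\Pi_{J_2}$, with the sign dictated by the orientation of that plane, the result agrees there with $\pm(L+X)\times\R^{J_0}$. Do the same for $Z\in\cZ$ and $\Pi_{J_1}$. Now shrink all these signed cycles, and the points $(p_j,0)$, by a homothety centered at $q_\cP$ until they lie in $B_\cP$. We call the shrunken cycles the \emph{detours} for $J_2$ and for $J_1$ at $\cP$, and the $N$ points the \emph{gates} of $\cP$.

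Let $\cF_J$ be the finite set of chains obtained by adding to $D_J$ one detour for $J$ at each partition in which $J$ was selected. Let $Y_J$ be the union of their supports. It is a compact polyhedron of codimension $|J|\geq2$.

\begin{lemma}\label{lem:install}
There is $r>0$ such that the balls $B(p,2r)$ about the gates are disjoint and the following hold.
\begin{itemize}
\item[(1)] Each $c\in\cF_J$ lies in $\Omega_J$ and has $\de c=\de D_J$.
\item[(2)] If the sets $J$ for which $y\in Y_J$ cover $[n]$, then $y$ is a gate.
\item[(3)] Let $p$ be a gate of $\cP$. Then $Y_J\cap B(p,2r)$ is contained in $\{y_J=p_J\}$ if $J\in\cP$, and is empty otherwise. A chain in $\cF_J$ which misses $p$ also misses $B(p,2r)$.
\item[(4)] Let $T$ be a set of gates which, for every $\cP\ni J$, contains fewer than $d(J,\cP)$ gates of $\cP$. Then some $c\in\cF_J$ misses $T$.
\end{itemize}
\end{lemma}

\begin{proof}
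Detours are cycles in $\inte I^n$, which gives (1).

For (2), suppose first that $y$ lies in none of the balls $B_\cP$. There $Y_J$ agrees with $D_J$, so the sets $J$ in question are pairwise disjoint. They then form a partition $\cP$, and $y=q_\cP$, a contradiction. So $y\in B_\cP$ for some $\cP$. Only the $Y_J$ with $J\in\cP$ enter this ball, so $y$ lies on all of them. The unselected blocks force $y_{J_0}=0$ in the coordinates centered at $q_\cP$, and then Lemma \ref{lem:crossing}(1) says that $y$ is a gate.

Statement (3) holds for small $r$ by Lemma \ref{lem:crossing}(2), as there are finitely many chains. Statement (4) follows from Lemma \ref{lem:crossing}(3), because detours at different partitions are chosen independently.
\end{proof}

\subsection{Emptying the cube}
For $t>0$ let $V=[-t,t]^n$. The translates $c+v$, with $c\in\cF_J$ and $v\in V$, will play the part of the bundles in our first attempt. The next lemma removes essentially all of the cube except for a small box about each gate.

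\begin{lemma}\label{lem:empty}
For all sufficiently small $t>0$ and every $\delta>0$, there is a diffeomorphism $\Theta$ of $\R^n$ such that:
\begin{itemize}
\item[(1)] $\Theta(c+v)$ is a $J$-probe for all $J\in\cJ$, $c\in\cF_J$ and $v\in V$.
\item[(2)] The part of $\Theta^{-1}(I^n)$ lying outside the boxes $p+V$, $p$ a gate, has volume less than $\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $U_J=Y_J+V$. We take $t<1/2$, and so small that $U_J\subset\Omega_J$ for all $J$. Then each $c+v$ is a $J$-probe, and its boundary lies outside $[-3/2,3/2]^n$.

Let $\Sigma$ be the set of points $y$ such that the sets $J$ with $y\in U_J$ cover $[n]$. By compactness and Lemma \ref{lem:install}(2), $\Sigma$ lies in any given neighborhood of the gates once $t$ is small. Near a gate $p$ of $\cP$, Lemma \ref{lem:install}(3) shows that a point $y\in\Sigma$ lies in $U_J$ for every $J\in\cP$, and so satisfies $|y_i-p_i|\leq t$ for all $i$. Thus, for small $t$,
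\begin{equation}\label{eq:sigma}
 \Sigma\subset\bigcup_p(p+V).
\end{equation}

\textbf{Corridors.} For $i\in[n]$ let
\[
 R_i=\{y:|y_i|<3/2,\ |y_j|<1\text{ for }j\neq i\},\qquad W_i=R_i\setminus\bigcup_{J\ni i}U_J .
\]
By the definition of $\Sigma$, the open sets $W_i$ cover $\inte I^n\setminus\Sigma$. Each $W_i$ contains $R_i\setminus I^n$, since $|y_i|<1$ on $U_J$ when $i\in J$.

We claim that $W_i$ is connected when $t$ is small. Let $f(y)=\dist_\infty(y,\bigcup_{J\ni i}Y_J)$ on $R_i$, so that $W_i=\{f>t\}$. The set $\{f>0\}$ is connected, being the complement in an open box of a closed polyhedron of codimension at least two. The function $f$ is continuous and semialgebraic. By Hardt's triviality theorem \cite{Har}, there is $t_0>0$ such that $f^{-1}(0,t_0)$ is homeomorphic to a product of $(0,t_0)$ with a fixed space, with $f$ as the projection. For $t<t_0$, a homeomorphism $(0,t_0)\to(t,t_0)$ which is the identity near $t_0$ then gives a homeomorphism from $\{f>0\}$ to $\{f>t\}$. This proves the claim. It is here that hypersurfaces could not have been used as probes.

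\textbf{Moving balls out.} The frontiers $\de W_i$ have measure zero. By Vitali's covering theorem there are finitely many disjoint closed round balls $C_\nu$ in the open set
\[
 \Big(\inte I^n\cap\bigcup_iW_i\Big)\setminus\bigcup_i\de W_i
\]
which cover $I^n\setminus\Sigma$ up to volume less than $\delta/2$. For each $i$, each ball is either contained in $W_i$ or disjoint from it. Choose $i(\nu)$ with $C_\nu\subset W_{i(\nu)}$.

Removing finitely many disjoint closed balls contained in $W_i$ leaves it connected. So there is a polygonal arc $\gamma_\nu\subset W_{i(\nu)}$ which joins $C_\nu$ to a point outside $I^n$ and misses the other balls. Since $n\geq3$, we may take the arcs to be pairwise disjoint. Choose pairwise disjoint connected open neighborhoods $O_\nu\subset W_{i(\nu)}$ of the sets $C_\nu\cup\gamma_\nu$, so thin that $\sum_\nu\vol(O_\nu\setminus C_\nu)<\delta/2$. There is a diffeomorphism compactly supported in $O_\nu$ which carries $C_\nu$ into $O_\nu\setminus I^n$: contract the ball to a tiny one, and move that along a path. Let $\Theta$ be the product of these diffeomorphisms. Then
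\[
 \Theta^{-1}(I^n)\subset\Big(I^n\cup\bigcup_\nu O_\nu\Big)\setminus\bigcup_\nu C_\nu ,
\]
which with \eqref{eq:sigma} gives (2).

To check (1), let $y\in U_J$ be a point moved by $\Theta$. Then $y$ and $\Theta(y)$ lie in the same $O_\nu$, and so in the same $W_i$. Since $W_i$ meets $U_J$ we have $i\notin J$, and therefore $W_i\subset R_i\subset\Omega_J$. Thus $\Theta(c+v)$ lies in $\Omega_J$. The boundary of $c+v$ lies outside all the $R_i$ and is not moved. Hence $\Theta(c+v)$ is a $J$-probe.
\end{proof}

\subsection{Narrowing the gates: proof of Theorem \ref{thm:template}}\label{sec:narrow}
Away from the gates many probes may run together, and a barrier could block them all in one place. We deal with this by making the gates so narrow that blocking probes anywhere else is no bargain. The constants are chosen in the order $r$, $\theta$, $t$, $\delta$.

\textbf{The map at a gate.} Choose $K_0$ so that every $Y_J$ is a union of at most $K_0$ simplices of dimension $n-|J|$, and put $K=K_0n^{n/2}$. Let $p$ be a gate of $\cP$, take it as the origin, and let $B_p=B(p,r)$. Let $\Lambda$ be the diagonal linear map which multiplies $\R^J$ by $d(J,\cP)^{1/|J|}$ for each $J\in\cP$. Its determinant is $d^2$. By cutting off a linear vector field we obtain a diffeomorphism $g'_p$, compactly supported in $B_p$, which equals $\Lambda$ on some smaller ball $B'_p$ about $p$.

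Fix $\theta\in(0,1)$ such that $1/\theta$ exceeds $K$ and the Lipschitz constants of all the $g'_p$. Let $g''_p$ be a radial diffeomorphism, compactly supported in $B'_p$, which is multiplication by $1/\theta$ near $p$ and is $(1/\theta)$-Lipschitz. (Use a radial profile with slope in $(0,1/\theta]$.) Let $g$ be the diffeomorphism of $\R^n$ equal to $g'_p\circ g''_p$ on each $B_p$ and to the identity elsewhere. Near $p$ it is $\Lambda/\theta$. Moreover,
\begin{equation}\label{eq:lip}
 \pi_J\circ g\ \text{ is }\ \big(d(J,\cP)^{1/|J|}/\theta\big)\text{-Lipschitz on }B_p\qquad(J\in\cP).
\end{equation}
Indeed, on $B'_p$ this map is $d(J,\cP)^{1/|J|}\,\pi_J\circ g''_p$, on the rest of $B_p$ it is $\pi_J\circ g'_p$, and $B_p$ is convex.

Choose $t$ small enough for Lemma \ref{lem:empty}, with $t\sqrt n<r$, and such that $g^{-1}$ is affine on each box $p+V$. Put $s=2t\theta$. With $\Theta$ as in Lemma \ref{lem:empty}, define the cube
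\[
 Q_0=g^{-1}\Theta^{-1}(I^n).
\]

\textbf{Volume.} There are $\beta_nN$ gates, and each set $g^{-1}(p+V)$ has volume $s^n/d^2$. The rest of $Q_0$ has volume at most $\delta\sup|\det Dg^{-1}|$. As $g$ does not depend on $\delta$, we can choose $\delta$ so that
\begin{equation}\label{eq:vol}
 \vol(Q_0)\leq(\beta_nN/d^2+\eta)\,s^n .
\end{equation}

\textbf{Area.} Let $J\in\cJ$, put $k=|J|$, and let $S\subset Q_0$ be a $J$-barrier. Then $\Theta g(S)$ is a $J$-barrier in $I^n$. By Lemmas \ref{lem:probe} and \ref{lem:empty}(1),
\begin{equation}\label{eq:meets}
 g(S)\ \text{ meets }\ c+v\quad\text{for all }c\in\cF_J\text{ and }v\in V .
\end{equation}
Let $S_p=S\cap B_p$ for each gate $p$, and let $S_0$ be the rest of $S$. Note that $g(S_p)\subset B_p$ and $g(S_0)=S_0$. Call a gate \emph{relevant} if its partition $\cP$ contains $J$, and in that case write $d_p=d(J,\cP)$. Choose $v\in V$ uniformly at random, and consider the events
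\[
 A_0=\{S_0\cap(Y_J+v)\neq\emptyset\},\qquad A_p=\{p_J+v_J\in\pi_Jg(S_p)\}\quad(p\text{ relevant}).
\]
We claim that, for every $v$,
\begin{equation}\label{eq:cover}
 1_{A_0}+\sum_{p\text{ relevant}}\frac{1_{A_p}}{d_p}\geq1 .
\end{equation}
If not, $A_0$ does not occur, and the set $T$ of relevant gates for which $A_p$ occurs satisfies the hypothesis of Lemma \ref{lem:install}(4). Take $c\in\cF_J$ missing $T$. By \eqref{eq:meets} there is a point $y\in g(S)$ on $c+v$. Since $A_0$ does not occur, $y\in g(S_p)$ for some gate $p$. Then $y-v$ is a point of $c$ in $B(p,2r)$. By Lemma \ref{lem:install}(3), $p$ is relevant, $c$ meets $p$, and $y_J=p_J+v_J$. So $A_p$ occurs and $p\in T$, contradicting the choice of $c$. This proves \eqref{eq:cover}.

It remains to estimate the probabilities. The vector $v_J$ is uniform in a $k$-cube of side $2t$, so by \eqref{eq:lip},
\[
 \Pr(A_p)\leq\frac{\cH^k(\pi_Jg(S_p))}{(2t)^k}\leq\frac{d_p\,\cH^k(S_p)}{s^k}.
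\]
Next let $\sigma$ be one of the simplices of $Y_J$, and let $\pi_\sigma$ be orthogonal projection onto the $k$-dimensional subspace normal to it. If $S_0$ meets $\sigma+v$, then $\pi_\sigma(v)$ lies in a fixed translate of $\pi_\sigma(S_0)$, which has measure at most $\cH^k(S_0)$. The fibers of $\pi_\sigma$ in $V$ have $(n-k)$-volume at most $(2t\sqrt n)^{n-k}$. Summing over $\sigma$, and using $K\leq1/\theta\leq1/\theta^k$,
\[
 \Pr(A_0)\leq\frac{K\,\cH^k(S_0)}{(2t)^k}\leq\frac{\cH^k(S_0)}{s^k}.
\]
Taking expectations in \eqref{eq:cover} gives
\[
 s^k\leq\cH^k(S_0)+\sum_p\cH^k(S_p)=\cH^k(S).
\]
Together with \eqref{eq:vol}, this shows that $Q=s^{-1}Q_0$ has properties (1) and (2). The proof of Theorem \ref{thm:template} is complete. With Lemma \ref{lem:codes} and Lemma \ref{lem:section}, so is that of Theorem \ref{thm:main}.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:mod}]
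By Theorem \ref{thm:main}, the indicator function of $Q$ is an admissible $\rho$ for both families. So both moduli are at most $\vol(Q)<\epsilon$, for every exponent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bes}]
Suppose that $\cP$ has $e$ singleton blocks and at least two other blocks. Then $n-e\geq4$. Apply Theorem \ref{thm:main} in the $n-e$ coordinates belonging to the other blocks, obtaining a cube $Q$, and consider $Q\times I^e$. Its volume is less than $2^e\epsilon$, and each singleton block contributes a factor $2$ to the left side of \eqref{eq:bes}. If $J$ is any other block, projection to $Q$ is $1$-Lipschitz and induces an isomorphism on the relevant relative homology, so $\area_J(Q\times I^e;G)\geq1$. Thus \eqref{eq:bes} would require $C>1/\epsilon$ for every $\epsilon$.

The converse is the classical argument, which we recall. Let $J$ be a block such that all the others are singletons. If $J=[n]$ there is nothing to prove. Otherwise, for $i\notin J$, let $\ell_i=\area_{\{i\}}(Q;G)$ be the distance in $Q$ between the $i$th pair of faces. Approximate the distance from one of these faces, to within $\alpha>0$, by a smooth function $f_i$ with $|\nabla f_i|\leq1+\alpha$. For almost every point of $\prod_{i\notin J}(\alpha,\ell_i-\alpha)$, its preimage under $(f_i)_{i\notin J}$ is a compact oriented manifold with corners which represents a generator of $H_{|J|}(Q,\de_JQ;\Z)$. So it is a $J$-section for every $G$. The Jacobian of this map is at most $(1+\alpha)^n$. The coarea formula, with $\alpha\to0$, gives \eqref{eq:bes} with $C=1$.
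\end{proof}

\subsection{What remains}
We end with two things which the construction does not do.

First, it gives no useful control on the boundary. Our cubes are smooth, but they are full of long thin fingers. If $\Phi$ is $\lambda$-bi-Lipschitz, the ratio $\area_J\cdot\area_{J^c}/\vol$ is at most $\lambda^{2n}$, and we have shown only that its supremum is unbounded as $\lambda\to\infty$. We do not know the rate of growth. Sparse codes, which were of no help above, may be needed for this question.

Second, both kinds of probe were allowed to leave the domain, each through its own faces. For a domain diffeomorphic to $S^k\times D^{n-k}$ one of the two families consists of closed cycles, and Lemma \ref{lem:empty} does not apply to it. We have not determined whether the analogue of Theorem \ref{thm:main} holds for such solid tori.

\appendix
\section{Random codes over the integers}\label{app:codes}
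Codes of the kind we need are closely related to the secret sharing schemes of Cramer and Fehr \cite{CF}, and we claim no novelty for their existence. Our construction calls for a matrix of zeros and ones, so we include a direct proof. It rests on an observation of Odlyzko \cite{Odl}: over any field, a subspace of dimension $j$ contains at most $2^j$ vectors of zeros and ones, because its elements are determined by some $j$ of their coordinates.

\begin{applemma}\label{lem:codes}
For all sufficiently large $m$, there is an $m\times m$ matrix $M$ of zeros and ones with distance at least $d=\lfloor m/(4\log_2m)\rfloor$.
\end{applemma}

\begin{proof}
First consider a $(d+1)\times(m-d)$ matrix $A$ whose top row is all ones and whose other entries are independent fair bits. Fix a prime $\ell$. Given the rows above it, each random row lies in their span mod $\ell$ with probability at most $2^{d-(m-d)}$. So the rows are dependent mod $\ell$ with probability at most $d\,2^{2d-m}$.

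Suppose $A:\Z^{m-d}\to\Z^{d+1}$ is not onto. Then its rows are dependent modulo some prime. We can take this prime to be at most $(d+1)!$. Indeed, if the rows are dependent over the rationals, then $2$ will do. Otherwise the prime divides a nonzero maximal minor, and such a minor has absolute value at most $(d+1)!$. Hence
\[
 \Pr(A\text{ is not onto})\leq(d+1)!\,d\,2^{2d-m}\leq m^{d+1}2^{2d-m}.
\]

Now let the entries of $M$ be independent fair bits. For subsets $T_1,T_2\subset[m]$ of size $d$, form two matrices. The first is the submatrix of $M$ with rows in $T_2$ and columns outside $T_1$. The second is the submatrix of $M^T$ with rows in $T_1$ and columns outside $T_2$. Add a top row of ones to each. Both are then distributed as $A$. Since $m^d\leq2^{m/4}$, the probability that one of them is not onto, for some choice of $T_1$ and $T_2$, is at most
\[
 2m^{2d}\cdot m^{d+1}2^{2d-m}\leq2m\,2^{2d-m/4}.
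\]
This tends to zero. Fix $M$ for which all these matrices are onto.

Given $T\subset[2m]$ with $|T|<d$, choose $T_1$ and $T_2$ with $T\subset T_1\cup(m+T_2)$. Since the first matrix is onto, there is $u\in\Z^m$, vanishing on $T_1$, with $\sum_iu_i=1$ and $(Mu)_h=0$ for $h\in T_2$. Since the second is onto, there is $b\in\Z^m$, vanishing on $T_2$, with $(M^Tb)_i=1$ for $i\in T_1$. The $X$-vector $(u,Mu)$ and the $Z$-vector $(\one-M^Tb,b)$ both vanish on $T$.
\end{proof}

\end{document}
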